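\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Ram}{\mathrm{Ram}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pp}{\mathfrak{p}}
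\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\lto}{\longrightarrow}

\begin{document}

\title[Quasi-periods and de Rham--Betti classes]{Quasi-periods and de Rham--Betti classes\\ on quaternionic Shimura surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a totally real field and let $\pi$ be a cuspidal automorphic representation of $\PGL_2(\A_F)$ of parallel weight two that is square-integrable at some finite place. We prove that the full period matrix of $\pi$ on a quaternionic Shimura surface, quasi-periods included, is the Kronecker product of its period matrices on two Shimura curves. We deduce the Grothendieck period conjecture for algebraic cycles, as formulated by Bost and Charles, for the adjoint Shimura surfaces of any quaternion algebra that ramifies at a finite place, and for infinitely many Hilbert modular surfaces.
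\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{intro}

Let $F$ be a totally real number field with adeles $\A$ and finite adeles $\A^{\infty}$, and let $\Qb$ be the algebraic closure of $\QQ$ in $\CC$. For a quaternion algebra $A$ over $F$ write $G_A$ for the $F$-group $A^{\times}/F^{\times}$, write $\Ram(A)$ for the set of places where $A$ ramifies, and write $\Sigma(A)$ for the set of real places where it splits. A compact open subgroup $U \leq G_A(\A^{\infty})$ determines a Shimura variety
$$
X_A^U:=G_A(F) \backslash (\CC-\RR)^{\Sigma(A)} \times G_A(\A^{\infty})/U,
$$
which we view over $\Qb$ by means of its canonical model. We fix a quaternion algebra $B$ that splits at exactly two real places:
\begin{equation}
\Sigma(B)=\{\sigma,\tau\}.
\end{equation}
Thus $X_B^U$ is a Hilbert modular surface if $B=M_2(F)$, and a projective surface otherwise.

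If $X$ is a smooth projective variety over $\Qb$, the class of a cycle of codimension $k$ lies in the intersection
\begin{equation}\label{int}
H^{2k}(X(\CC),(2\pi i)^k\QQ) \cap H^{2k}_{\dR}(X/\Qb),
\end{equation}
taken in $H^{2k}(X(\CC),\CC)$. The Grothendieck period conjecture, in the form studied by Bost and Charles \cite{BC}, asserts that \eqref{int} is spanned by such classes. It is open already for divisors on surfaces. For $k=1$ it is known for abelian varieties, by W\"ustholz's analytic subgroup theorem \cite{An, Bo}, and for K3 surfaces and hyperk\"ahler varieties, by the Kuga--Satake correspondence \cite{BC}. Kreutz, Shen and Vial \cite{KSV} extended these results to algebraic coefficients and to certain higher codimensions. In each case one starts from a motivic relation with an abelian variety. No such relation is known for the surfaces $X_B^U$ in general.

We say that a cuspidal automorphic representation $\pi$ of $\PGL_2(\A)$ has \emph{weight two} if each of its archimedean components is the discrete series of weight two. Its Jacquet--Langlands transfer to $G_A(\A)$, when it exists, is denoted $\pi^A=\pi^A_{\infty} \otimes \pi^{A,\infty}$. Our main result is the following:

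\begin{thm}\label{thm-main}
Let $X$ be a smooth projective model of $X_B^U$ over $\Qb$. Suppose that every $\pi$ of weight two with $(\pi^{B,\infty})^U \neq 0$ is square-integrable at some finite place. Then $H^{2}(X(\CC),2\pi i\QQ) \cap H^{2}_{\dR}(X/\Qb)$ is spanned by classes of divisors.
\end{thm}

The hypothesis holds for every $U$ as soon as $B$ ramifies at a finite place, and hence always if $[F:\QQ]$ is odd. It also holds for the Hilbert modular surfaces of level $U_0(\mathfrak{n})$, with $\mathfrak{n}$ squarefree, over any real quadratic field that has no cusp form of weight two and level one, such as $\QQ(\sqrt{5})$.

The theorem rests on a period relation. Let $M_A(\pi)$ be the multiplicity space of $\pi^{A,\infty}$ in the middle cohomology of the varieties $X_A^U$ (see \S \ref{coho}). It has dimension $2^{|\Sigma(A)|}$, and it carries a Betti $\Qb$-structure, a de Rham $\Qb$-structure and a Hodge decomposition. Suppose that $\pi^B$ exists and that $\pi$ is square-integrable at the finite place $q$. Define quaternion algebras $B_{\sigma}$ and $B_{\tau}$ by
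\begin{equation}\label{Bsigma}
\Ram(B_{\sigma})=\Ram(B) \,\triangle\, \{\tau,q\}, \qquad \Ram(B_{\tau})=\Ram(B) \,\triangle\, \{\sigma,q\},
\end{equation}
where $\triangle$ is the symmetric difference. They give Shimura curves, and $\pi$ transfers to both.

\begin{thm}\label{thm-periods}
There is an isomorphism
$$
\Phi: M_{B_{\sigma}}(\pi) \otimes M_{B_{\tau}}(\pi) \lto M_B(\pi)
$$
that respects the Betti $\Qb$-structures, the de Rham $\Qb$-structures and the Hodge decompositions.
\end{thm}

In suitable bases, then, the $4 \times 4$ period matrix of $\pi$ is the Kronecker product of two $2 \times 2$ matrices of abelian integrals. Relations of this kind go back to Oda \cite{O1, O2}, and an isomorphism of Hodge--de Rham structures is predicted by the Tate conjecture (compare the introduction of \cite{IP1}). Harris \cite{H3} proved the corresponding factorization of Petersson norms, and Yoshida \cite{Yo} and Guitart and Molina \cite{GM} studied the periods of the holomorphic form. These results are obtained from critical values of $L$-functions, which see only the graded pieces of the Hodge filtration. The new point in Theorem \ref{thm-periods} is that it also determines the quasi-periods, that is, the position of the algebraic classes relative to the Hodge decomposition. This is what is needed to apply W\"ustholz's theorem.

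We also obtain a result in every codimension on products of surfaces:

\begin{thm}\label{thm-products}
For $1 \leq i \leq r$ let $(F_i,B_i,\pi_i)$ be as in Theorem \ref{thm-periods}, with $\pi_i$ nondihedral. Then every class in $\big(\otimes_{i=1}^r M_{B_i}(\pi_i)\big)(r)$ that is rational for both $\Qb$-structures is of Hodge type $(0,0)$.
\end{thm}

The dimension of this space of classes is computed in Proposition \ref{count}.

\begin{rems}
(1) The assumption at a finite place guarantees that the two Shimura curves exist. Without it no abelian variety is known to be attached to $\pi$ in general, and we prove nothing in that case.

(2) We work with adjoint groups because \S \ref{sec-toric} requires a trivial central character. We do not show that $\Phi$ is induced by an algebraic cycle, or that it is compatible with the Galois action on $\ell$-adic cohomology.
\end{rems}

The paper is organized as follows. In \S \ref{sec-dRB} we recall the input from transcendence theory and apply it to tensor products. We fix notation for cohomology in \S \ref{coho} and compare Betti structures in \S \ref{sec-toric}. The de Rham structures are compared in \S\S \ref{sec-aux}--\ref{sec-nonvan}. For this we map a cover of $X_B \times X_{B_{\sigma}}$ to a Shimura variety of dimension $7$, and we use a cohomology theory on the latter that is de Rham cohomology in the direction of $\sigma$ and coherent cohomology in the direction of $\tau$. The use of a skew-hermitian space of rank three and of the Kudla--Millson form is taken from Ichino and Prasanna \cite{IP2}, who treat two quaternion algebras with the same ramification at infinity. The mixed cohomology theory is what allows the ramification to differ. The theorems are proved in \S \ref{sec-main}.

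\section{Tensor products of de Rham--Betti structures}\label{sec-dRB}

By a \textbf{de Rham--Betti structure} we mean a finite dimensional complex vector space $M$ with two $\Qb$-structures $M_{\mathrm{B}}$ and $M_{\dR}$. A \textbf{de Rham--Betti class} is an element of $M_{\mathrm{B}} \cap M_{\dR}$. The twist $M(n)$ is obtained by multiplying $M_{\mathrm{B}}$ by $(2\pi i)^n$. These objects form a neutral Tannakian category over $\Qb$, with unit $\Qb$. The Tannaka group of any object is connected, because an object with finite group has algebraic periods and is therefore trivial \cite[\S 2]{KSV}. We use W\"ustholz's theorem in the following form \cite[Theorem 1]{KSV}:

\begin{thm}[W\"ustholz, Kreutz--Shen--Vial]\label{Wus}
Let $J$ be an abelian variety over $\Qb$. Then $H^1(J)$ is a semisimple de Rham--Betti structure, and every de Rham--Betti class in $H^2(J)(1)$ is a $\Qb$-linear combination of divisor classes.
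\end{thm}

Applying this to a product, we see that every morphism $H^1(J) \to H^1(J')$ comes from $\Hom(J',J) \otimes \Qb$. In particular, summands of $H^1(J)$ inherit a Hodge decomposition, and morphisms between such summands preserve it.

The next proposition is proved by Ribet's method, which is applied to products of elliptic curves in \cite{KSV} and to Hilbert modular Galois representations in \cite{GH}.

\begin{prop}\label{count}
Let $P_1,\dots,P_s$ be pairwise nonisomorphic simple summands of the $H^1$ of abelian varieties over $\Qb$. Assume that each has Hodge numbers $h^{1,0}=h^{0,1}=1$ and determinant $\Qb(-1)$. If $m_1+\dots+m_s=2r$, then the de Rham--Betti classes in $\big(\otimes_j P_j^{\otimes m_j}\big)(r)$ are of type $(0,0)$. The space they form is zero if some $m_j$ is odd, and otherwise has dimension
$$
\prod_{j=1}^s \left(\binom{m_j}{m_j/2}-\binom{m_j}{m_j/2-1}\right).
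$$
\end{prop}

\begin{proof}
The Tannaka group $\cG$ of $\oplus_j P_j$ is connected and reductive. It acts irreducibly on $P_j$, so its derived group $\cG'$ maps onto $\SL(P_j)$. Suppose that $\cG'$ does not map onto $\SL(P_i) \times \SL(P_j)$ for some $i \neq j$. By Goursat's lemma $\Hom_{\cG'}(P_j,P_i)$ is then a line. If $\cG$ acts on it by $\chi$, then $P_i \cong P_j \otimes \chi$. Taking determinants gives $\chi^2=1$, so $\chi=1$ by connectedness, a contradiction. A semisimple subalgebra of $\mathfrak{sl}_2^s$ that surjects onto each pair of factors is the whole algebra, so $\cG'=\prod_j\SL(P_j)$.

Thus $\cG$ lies between $\cG'$ and the group of tuples with equal determinants. The latter group contains the Hodge cocharacter, and is generated by $\cG'$ and the scalars, which act trivially on $\big(\otimes_j P_j^{\otimes m_j}\big)(r)$. Hence the de Rham--Betti classes are the invariants of $\cG'$ in the Betti structure, and they have type $(0,0)$. The invariants of $\SL_2$ in a tensor power of its standard representation are counted in \cite[Lemmas 2.1 and 2.2]{GH}.
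\end{proof}

\section{The cohomology of quaternionic Shimura varieties}\label{coho}

From now until \S \ref{sec-main} we fix $\pi$ and $q$ as in Theorem \ref{thm-periods}. Let $A \in \{B,B_{\sigma},B_{\tau}\}$ and $n=|\Sigma(A)|$. For the facts recalled in this section see \cite{Harder, O1, O2}.

Choose a $\Qb$-model of $\pi^{A,\infty}$ and put
$$
M_A(\pi):=\Hom_{G_A(\A^{\infty})}\big(\pi^{A,\infty},\varinjlim_U H^n(X_A^U,\CC)\big).
$$
Hecke correspondences are defined over $\Qb$, so this is a de Rham--Betti structure. The $\pi^{A,\infty}$-isotypic part of the cohomology is a direct summand that is represented by harmonic cusp forms. These forms have degree exactly one in each of the $n$ variables. The isotypic component of a closed form of moderate growth is determined by its integrals against them.

For $v \in \Sigma(A)$ the involution $z_v \mapsto \overline{z}_v$ commutes with the Hecke operators. It induces an involution $c_v$ of $M_A(\pi)$ that preserves the Betti structure. The classes of type $(n,0)$ form a line that is rational for the de Rham structure, and we choose a de Rham rational generator $\omega_A$. The classes
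\begin{equation}\label{basis}
c_I\omega_A, \qquad c_I:=\prod_{v \in I}c_v, \quad I \subseteq \Sigma(A),
\end{equation}
are a basis of $M_A(\pi)$, and $c_I\omega_A$ is antiholomorphic exactly in the variables in $I$. For $\varepsilon \in \{\pm\}^{\Sigma(A)}$ let $e_A^{\varepsilon}$ be a Betti rational generator of the line on which each $c_v$ acts by $\varepsilon_v$. Define $p_A(\varepsilon) \in \CC^{\times}$ by
\begin{equation}\label{pA}
\omega_A=\sum_{\varepsilon}p_A(\varepsilon)e_A^{\varepsilon}.
\end{equation}

The representation $\pi^{A,\infty}$ is self-dual. Integration of wedge products therefore gives a perfect pairing $\langle\,,\rangle$ on $M_A(\pi)$, with values in $\Qb$ on the Betti structure and in $(2\pi i)^n\Qb$ on the de Rham structure. It satisfies
\begin{equation}\label{pairing}
\langle c_vx,c_vy\rangle=-\langle x,y\rangle, \qquad \langle \omega_A,c_I\omega_A\rangle=0 \quad \textrm{if } I \neq \Sigma(A).
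\end{equation}
By \eqref{basis} these two properties determine a bilinear form up to a scalar. When $n=1$ the pairing is alternating, so $\det M_A(\pi) \cong \Qb(-1)$.

We abbreviate $M=M_B(\pi)$, $\omega=\omega_B$ and $p=p_B$, and for $v \in \{\sigma,\tau\}$ we write $M_v$, $\omega_v$, $p_v$, $e_v^{\pm}$ for the objects attached to $B_v$. Define
\begin{equation}\label{Phi}
\Phi:M_{\sigma} \otimes M_{\tau} \lto M, \qquad c_{\sigma}^a\omega_{\sigma} \otimes c_{\tau}^b\omega_{\tau} \longmapsto c_{\sigma}^ac_{\tau}^b\omega.
\end{equation}
This is an isomorphism that respects the Hodge decompositions. We will show that it respects both $\Qb$-structures.

\section{Periods over tori}\label{sec-toric}

Write $x \sim y$ if $x/y \in \Qb^{\times}$. In this section we compare the periods \eqref{pA} by means of central $L$-values. The method is not new (compare \cite{O2, Yo, GM}), but we give the proof of the statement that we need.

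By a theorem of Shimura \cite{Sh, RT} there are numbers $u(s) \in \CC^{\times}$, indexed by systems $s$ of signs at the real places, such that
$$
L(\tfrac{1}{2},\pi \otimes \nu) \in u\big((\nu_v(-1))_{v|\infty}\big)\Qb
$$
for every quadratic Hecke character $\nu$.

\begin{lem}\label{Wald}
There is a constant $C_A \in \CC^{\times}$ such that
$$
p_A(\varepsilon)^2 \sim C_A\,u(\varepsilon,s)\,u(\varepsilon,-s)
$$
for all $\varepsilon \in \{\pm\}^{\Sigma(A)}$ and all systems $s$ of signs at the remaining real places.
\end{lem}

\begin{proof}
For a quadratic character $\nu$ put $\epsilon_v(\nu):=\nu_v(-1)\epsilon(\tfrac12,\pi_v \otimes \nu_v)$. This sign does not depend on $\nu_v$ if $\pi_v$ is a principal series, and it takes both values if $\pi_v$ is square-integrable \cite{W2}. At a real place it is $-\nu_v(-1)$.

Choose $\nu$ with signs $(\varepsilon,s)$ and, by adjusting $\nu_q$, with $\prod_v\epsilon_v(\nu)=1$. Choose $\nu'$ with signs $(\varepsilon,-s)$ such that $\epsilon_v(\nu') \neq \epsilon_v(\nu)$ exactly for $v \in \Ram(A)$. Since $\Ram(A)$ has even cardinality, both $\pi \otimes \nu$ and $\pi \otimes \nu'$ have root number $1$. In this situation there are infinitely many quadratic twists with nonzero central value and the same components at any given finite set of places \cite{W2}, \cite[Theorem B]{FH}. We may therefore assume that $\nu \neq \nu'$ and
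$$
\Lambda:=L(\tfrac12,\pi \otimes \nu)L(\tfrac12,\pi \otimes \nu') \neq 0.
$$

The quadratic field $F'$ attached to $\nu\nu'$ is split at $\Sigma(A)$ and nonsplit at $\Ram(A)$. It gives a torus $T=F'^{\times}/F^{\times} \leq G_A$ with a character $\chi=\nu \circ \mathrm{N}_{F'/F}$. Give $T(F_v)$ the measure $dx/|x|$ for $v \in \Sigma(A)$, mass one at the other real places, and a rational measure at the finite places. Choose $g_{\infty} \in G_A(F \otimes \RR)$ conjugating $T(F_v)$ to the diagonal torus for $v \in \Sigma(A)$. For a $\Qb$-rational vector $w \in \pi^{A,\infty}$ let $f_w$ be the automorphic form attached to the holomorphic form $\omega_A(w)$, and put
$$
P(w):=\int_{T(F) \backslash T(\A)}f_w(tg_{\infty})\chi(t)\,dt.
$$
This is the integral of $\omega_A(w)$ over a $\Qb$-linear combination of compact real tori. The involution $c_v$ acts on these tori as translation by $\mathrm{diag}(-1,1) \in T(F_v)$, so it multiplies the cycle by $\nu_v(-1)=\varepsilon_v$. Hence $P(w) \in p_A(\varepsilon)\Qb$.

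Waldspurger's formula \cite{W1}, \cite[Theorem 1.4]{YZZ} reads
$$
P(w)P(w')=C\Lambda\prod_v\alpha_v,
$$
where $\alpha_v$ is the normalized integral of a local matrix coefficient against $\chi_v$. By the class number formula, the class of $C$ modulo $\Qb^{\times}$ does not depend on $\nu$ and $\nu'$, since the signature of $F'$ is fixed. At a finite place the integral is a finite sum of geometric series with algebraic terms, so $\alpha_v \in \Qb$. It is nonzero for suitable $w,w'$, because our condition on $\epsilon_v(\nu)\epsilon_v(\nu')$ is the criterion of Tunnell and Saito \cite[Theorem 1.3]{YZZ}. At $v \in \Sigma(A)$ the integral is, up to sign, a fixed nonzero multiple of $\int_0^{\infty}(1+x)^{-2}dx$. At the other real places the representation is trivial. The lemma follows.
\end{proof}

By \eqref{pA} and \eqref{Phi} we have
\begin{equation}\label{t}
\Phi(e_{\sigma}^{\varepsilon} \otimes e_{\tau}^{\varepsilon'})=t(\varepsilon,\varepsilon')\,e_B^{\varepsilon,\varepsilon'}, \qquad t(\varepsilon,\varepsilon'):=\frac{p(\varepsilon,\varepsilon')}{p_{\sigma}(\varepsilon)p_{\tau}(\varepsilon')}.
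\end{equation}

\begin{cor}\label{Betti}
One has
\begin{align*}
t(+,+)\,t(+,-) &\sim t(-,+)\,t(-,-),\\
t(+,+)\,t(-,+) &\sim t(+,-)\,t(-,-).
\end{align*}
\end{cor}

\begin{proof}
Fix signs $s$ outside $\{\sigma,\tau\}$. Group the four factors of
$$
u(\varepsilon,+,s)\,u(\varepsilon,+,-s)\,u(\varepsilon,-,s)\,u(\varepsilon,-,-s)
$$
in pairs in two ways. Lemma \ref{Wald} then gives
$$
C_B^{-2}\,p(\varepsilon,+)^2p(\varepsilon,-)^2 \sim C_{B_{\sigma}}^{-2}\,p_{\sigma}(\varepsilon)^4.
$$
Thus $t(\varepsilon,+)t(\varepsilon,-)$ is independent of $\varepsilon$ modulo $\Qb^{\times}$. The second relation follows by symmetry.
\end{proof}

\section{An auxiliary Shimura variety}\label{sec-aux}

Let $D$ be the quaternion algebra with $\Ram(D)=\{\tau,q\}$. Its Brauer class is the sum of those of $B$ and $B_{\sigma}$. There is therefore a skew-hermitian space $V_1$ of rank two and trivial discriminant over $D$ whose connected similitude group is $(B^{\times} \times B_{\sigma}^{\times})/F^{\times}$ \cite{IP1}. Let $G_1$ be the identity component of $\UU(V_1)$. It comes with a central isogeny
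\begin{equation}\label{isog}
G_1 \lto G_B \times G_{B_{\sigma}}.
\end{equation}
At a place where $D$ splits we regard a skew-hermitian space as a quadratic space of twice the rank. Then $V_{1,\sigma}$ has signature $(2,2)$, and $V_{1,v}$ is definite at the real places $v \neq \sigma,\tau$.

By weak approximation there is a skew-hermitian line $V_2$ that is definite at $\sigma$ and is such that
$$
V:=V_1 \oplus V_2
$$
is definite at the real places $v \neq \sigma,\tau$. The discriminant of $V_2$ defines a CM extension $E/F$, whose quadratic character we call $\eta$. Let $G$ be the identity component of $\UU(V)$. We have
$$
G(F_{\sigma})=\SO(4,2), \qquad G(F_{\tau})=\SO^*(6),
$$
and $G$ is compact at the other real places. Choose a maximal connected compact subgroup $K=\prod_{v|\infty}K_v$ adapted to the decomposition of $V$, so that $K_{\sigma}=\SO(4) \times \SO(2)$ and $K_{\tau}=\UU(3)$. Let $K_1 \leq K$ be the corresponding subgroup for $G_1$.

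Let $D^1$ be the group of elements of norm one in $D$, that is, the unitary group of a hermitian line. The quotient $[D^1]:=D^1(F) \backslash D^1(\A)$ is compact. We use the Weil representations of the dual pairs $(D^1,\UU(V))$ and $(D^1,\UU(V_i))$ with Kudla's splittings \cite{Ku, IP2}. Thus, where $D$ splits, the orthogonal group acts linearly on the Schwartz space of the quadratic space. The theta kernels satisfy
\begin{equation}\label{seesaw}
\Theta(g,h;\varphi_1 \otimes \varphi_2)=\Theta_1(g,h;\varphi_1)\,\Theta_2(g,1;\varphi_2)
\end{equation}
for $g \in D^1(\A)$ and $h \in G_1(\A)$. At the real places we use Fock models, and we call the constant polynomial the vacuum. For $V$ at $\sigma$ and at $\tau$ these models are
\begin{equation}\label{Fock}
\cF_{\sigma}=\Sym(\CC^4) \otimes \Sym(\CC^2), \qquad \cF_{\tau}=\Sym(\CC^3 \otimes \CC^2) \otimes \delta,
\end{equation}
as representations of $\Or(4) \times \Or(2)$ and of $\UU(3) \times D^1(F_{\tau})$ respectively. Here $\delta$ is the determinant of $\UU(3)$.

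For $v \in \{\sigma,\tau\}$ let $\pp_v=\pp_v^+ \oplus \pp_v^-$ be the complexified tangent space of $G(F_v)/K_v$. At $\sigma$ we choose either invariant complex structure. At $\tau$ we choose the one for which $\pp_{\tau}^-$ kills the vacuum; then $\pp_{\tau}^+=\wedge^2\CC^3$. For neat levels $U$ and $U_1 \leq U$ put
$$
S:=G(F) \backslash G(\A)/KU, \qquad Z:=G_1(F) \backslash G_1(\A)/K_1U_1.
$$
These are finite unions of connected Shimura varieties, of dimensions $7$ and $3$. We identify the real groups in \eqref{isog} with $\PGL_2(\RR)$ compatibly with the complex structures. At suitable levels we obtain holomorphic maps
\begin{equation}\label{maps}
\iota:Z \lto S, \qquad \jmath:Z \lto X_B \times X_{B_{\sigma}},
\end{equation}
of which the second is finite \'etale. Both are algebraic and send special points to special points, so they are defined over $\Qb$.

Finally, let $k_0 \in G_1(F_{\sigma})=\SO(2,2)$ be the product of a reflection in the positive plane and a reflection in the negative plane. It normalizes $K_1$ and $K$. Its image under \eqref{isog} lies in the nonidentity component of both factors. Hence right translation by $k_0$ on $Z$ covers the involution $c_{\sigma} \times c_{\sigma}$ of $X_B \times X_{B_{\sigma}}$.

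\section{Partial de Rham cohomology}\label{sec-partial}

The cotangent bundle of $S$ is a sum $\Omega_{\sigma} \oplus \Omega_{\tau}$, and similarly for $Z$. Let $\cE$ be the line bundle on $S$ whose sections are the functions that transform under $K_{\tau}$ by $\delta$. Now $\wedge^3\pp_{\tau}^+=\delta^2$, while the holomorphic tangent line of $Z$ at $\tau$ is $\wedge^2\CC^2=\delta|_{\UU(2)}$. Thus there are homogeneous isomorphisms
\begin{equation}\label{E}
\cE^{\otimes 2} \cong \wedge^3\Omega_{\tau}, \qquad \iota^*\cE \cong \Omega_{Z,\tau}.
\end{equation}

Let $\cA$ be the space of automorphic forms on $G(F) \backslash G(\A)/U$. Consider the complex
$$
C^{\bullet}(\cA):=\Hom_K\big(\wedge^{\bullet}(\pp_{\sigma} \oplus \pp_{\tau}^-) \otimes \delta,\ \cA\big)
$$
of $\cE$-valued differential forms, with the differential $d_{\sigma}+\overline{\partial}_{\tau}$. Put
$$
H(S):=H^2(C^{\bullet}(\cA)).
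$$
By \eqref{E} an element of $C^i(\cA)$ restricts to an $(i+1)$-form on $Z$ that is divisible by $dz_{\tau}$. On such forms $d=d_{\sigma}+\overline{\partial}_{\tau}$. Restriction therefore gives a map
\begin{equation}\label{r}
r:H(S) \lto H^3(Z,\CC).
\end{equation}

\begin{prop}\label{rational}
The space $H(S)$ is finite dimensional and has a $\Qb$-structure that is preserved by the Hecke operators. After multiplication by a nonzero constant, $r$ maps this structure into $H^3_{\dR}(Z/\Qb)$.
\end{prop}

\begin{proof}
Let $\overline{S}$ be a smooth toroidal compactification over $\Qb$, with $\overline{S}=S$ if $S$ is compact. The automorphic bundles $\Omega_{\sigma}$ and $\Omega_{\tau}$ and their canonical extensions are defined over $\Qb$ \cite{H1, H2}. A square root of a line bundle defined over $\Qb$ descends uniquely to $\Qb$. Hence $\cE$ and $\cE^{\mathrm{can}}$ are defined over $\Qb$ by \eqref{E}, compatibly with the action of $G(\A^{\infty})$ on the tower.

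The sheaves $(\wedge^{\bullet}\Omega_{\sigma} \otimes \wedge^3\Omega_{\tau})^{\mathrm{can}}$ form a subcomplex of the logarithmic de Rham complex. This gives a logarithmic connection on $\cE^{\otimes 2}$ in the direction of $\sigma$, defined over $\Qb$, and hence one on $\cE$. So
$$
\mathcal{K}^{\bullet}:=\big((\wedge^{\bullet}\Omega_{\sigma} \otimes \cE)^{\mathrm{can}},\partial_{\sigma}\big)
$$
is a complex of sheaves over $\Qb$. The Hecke operators act on its hypercohomology by pullback and trace, so they are defined over $\Qb$ as well.

Su \cite{Su} proves that the canonical extension of an automorphic vector bundle has a fine resolution by Dolbeault forms all of whose invariant derivatives have moderate growth. He also proves that on global sections the inclusion of the subcomplex with automorphic coefficients is a quasi-isomorphism. Both assertions can be checked on connected components, so they apply to $S$. When $S$ is compact they amount to Dolbeault's theorem and Hodge theory. The operator $\partial_{\sigma}$ preserves the resolutions and the automorphic subcomplexes. Filtering by the degree in $\Omega_{\sigma}$, we obtain a Hecke equivariant isomorphism
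$$
H(S) \cong \mathbb{H}^2(\overline{S},\mathcal{K}^{\bullet}) \otimes_{\Qb} \CC.
$$

Under this isomorphism $r$ is induced by $\iota^*$, the second isomorphism in \eqref{E}, and the inclusion of $\wedge^{\bullet}\Omega_{Z,\sigma} \otimes \Omega_{Z,\tau}$ in $\Omega_Z^{\bullet+1}$. It remains to show that this second isomorphism is a constant multiple of one defined over $\Qb$. The Baily--Borel boundary of $Z$ is empty or of codimension two. Hence holomorphic sections of the algebraic line bundle $\mathcal{H}om(\iota^*\cE,\Omega_{Z,\tau})$ are algebraic, and on each component of $Z$ they form a line defined over $\Qb$. This gives the assertion on each component. The group $G_1(\A^{\infty})$ acts on both bundles over $\Qb$, preserves \eqref{E}, and permutes the components transitively by real approximation. So the same constant serves for all of them.
\end{proof}

\section{Hecke eigenspaces attached to theta lifts}\label{sec-theta}

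Let $\gamma$ be a nontrivial irreducible automorphic representation of $D^1(\A)$. Extend it to $D^{\times}$, transfer it to $\GL_2$ and take the adjoint lift \cite{GJ}. The result is a representation $\Ad(\gamma)$ of $\GL_3(\A)$ that is an isobaric sum of unitary cuspidal representations. We call $\gamma$ \textbf{good} if $\eta$ is not one of the summands.

Let $R$ be a finite set of places, containing the real ones, outside of which all our data are unramified. We use the unramified Hecke operators at the places $v \notin R$ that are invariant under the full orthogonal group. An eigensystem for these operators is the same as a family of Satake parameters in the standard representation of dimension six. Let $\lambda=\lambda_{\gamma}$ be the eigensystem of
\begin{equation}\label{param}
(\Ad(\gamma) \otimes \eta) \boxplus |\cdot| \boxplus 1 \boxplus |\cdot|^{-1}.
\end{equation}
By the unramified theta correspondence \cite{Ra}, theta lifts of $\gamma$ to $G$ have this eigensystem. Let $\cA_{\lambda} \leq \cA$ be the generalized eigenspace.

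We need to control all of $\cA_{\lambda}$, and not only the theta lifts of $\gamma$. As in \cite{BMM}, we do this with a pole of the standard $L$-function. The next theorem is a special case of Yamana's extension of the criterion of Kudla and Rallis \cite[\S\S 9--10]{Y2}; the Siegel--Weil formula for quaternionic dual pairs is proved in \cite{Y1}.

\begin{thm}[Yamana]\label{Yam}
Let $\widetilde{\Pi}$ be a cuspidal automorphic representation of $\UU(V)(\A)$ whose partial standard $L$-function has a pole at $s=2$. Then a twist of $\widetilde{\Pi}$ by a character trivial on $G(\A)$ has a nonzero theta lift to the unitary group of some hermitian line over $D$.
\end{thm}

\begin{prop}\label{shape}
Let $\gamma$ be good. Then every $\beta \in \Hom_{K_{\sigma}}(\wedge^2\pp_{\sigma},\cA_{\lambda})$ is of type $(1,1)$ and satisfies $k_0\beta=-\beta$.
\end{prop}

\begin{proof}
We first show that $\cA_{\lambda}$ consists of cusp forms. A proper parabolic subgroup of $G$, if there is one, has Levi factor $D^{\times} \times E^1$. If a form in $\cA_{\lambda}$ had a nonzero constant term, then $\lambda$ would be the eigensystem of $\rho \boxplus \rho^{\vee} \boxplus \kappa$. Here $\kappa$ is automorphically induced from a unitary Hecke character of $E$, and $\rho$ is the transfer of an automorphic representation of $D^{\times}$. Thus $\rho$ is cuspidal or of the form $\mu|\cdot| \boxplus \mu$. By the theorem of Jacquet and Shalika \cite{JS}, this isobaric sum equals \eqref{param}. Looking at the nonunitary summands, we find that $\rho$ or $\rho^{\vee}$ is $|\cdot| \boxplus 1$. But then $\Ad(\gamma) \otimes \eta=1 \boxplus \kappa$, so $\gamma$ is not good.

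Now let $\Pi$ be a cuspidal representation of $G(\A)$ with eigensystem $\lambda$. Its partial standard $L$-function is
$$
L^R(s,\Ad(\gamma) \otimes \eta)\,\zeta_F^R(s+1)\zeta_F^R(s)\zeta_F^R(s-1).
$$
The first three Euler products converge absolutely at $s=2$ \cite{JS}, so there is a pole at that point. The representation $\Pi$ occurs in the restriction of a cuspidal representation of $\UU(V)(\A)$. By Theorem \ref{Yam}, $\Pi_{\sigma}$ or its dual is a quotient of $\cF_{\sigma}$. Let $K'=\mathrm{S}(\Or(4) \times \Or(2))$, the group generated by $K_{\sigma}$ and $k_0$. Since the $K'$-types of $\cF_{\sigma}$ are stable under duality, every $K'$-type of $\cA_{\lambda}$ occurs in $\cF_{\sigma}$. It therefore suffices to prove the proposition with $\cF_{\sigma}$ in place of $\cA_{\lambda}$.

We have $\pp_{\sigma}=\CC^4 \otimes \CC^2$, so
$$
\wedge^2\pp_{\sigma}=(\Sym^2\CC^4 \otimes \wedge^2\CC^2) \oplus (\wedge^2\CC^4 \otimes \Sym^2\CC^2).
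$$
The representation $\Sym(\CC^4)$ is a sum of spaces of spherical harmonics, of dimensions $1,4,9,\dots$. These are irreducible and pairwise nonisomorphic under $\SO(4)$. On the other hand $\wedge^2\CC^4$ is a sum of two irreducible representations of dimension $3$. So by \eqref{Fock} the map $\beta$ vanishes on the second summand. The first summand has weight zero under $\SO(2)$, hence is of type $(1,1)$.

Any $\SO(4)$-map $\Sym^2\CC^4 \to \Sym(\CC^4)$ commutes with $\Or(4)$. Any $\SO(2)$-invariant vector of $\Sym(\CC^2)$ is invariant under $\Or(2)$. Since $\Or(2)$ acts on $\wedge^2\CC^2$ by the determinant, $k_0\beta=-\beta$.
\end{proof}

Follow \eqref{r} by the trace map of $\jmath$ and by the projection onto the isotypic component of $\pi^{B,\infty} \otimes \pi^{B_{\sigma},\infty}$. We obtain
\begin{equation}\label{rpi}
r_{\pi}:H(S) \lto M \otimes M_{\sigma} \otimes \pi^{B,\infty} \otimes \pi^{B_{\sigma},\infty}.
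\end{equation}
Let $H(S)_{\lambda} \leq H(S)$ be the generalized eigenspace of $\lambda$, and put
\begin{equation}\label{xi}
\xi:=\omega \otimes c_{\sigma}\omega_{\sigma}-c_{\sigma}\omega \otimes \omega_{\sigma} \in M \otimes M_{\sigma}.
\end{equation}

\begin{cor}\label{line}
If $\gamma$ is good, then $r_{\pi}(H(S)_{\lambda})$ is contained in $\xi \otimes \pi^{B,\infty} \otimes \pi^{B_{\sigma},\infty}$.
\end{cor}

\begin{proof}
The Hecke operators act locally finitely on $\cA$. So a class in $H(S)_{\lambda}$ is represented by a cocycle $\beta$ with values in $\cA_{\lambda}$. Its restriction to $Z$ is the sum of a form divisible by $dz_{\tau} \wedge d\overline{z}_{\tau}$ and a form $\beta' \wedge dz_{\tau}$, where $\beta'$ has degree two in the two variables at $\sigma$. The first has zero wedge product with the harmonic cusp forms on $X_B \times X_{B_{\sigma}}$. By Proposition \ref{shape}, $\beta'$ has type $(1,1)$ and changes sign under $k_0$.

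Hence the image of $\beta$ involves only the basis vectors $\omega \otimes c_{\sigma}\omega_{\sigma}$ and $c_{\sigma}\omega \otimes \omega_{\sigma}$, and it changes sign under $c_{\sigma} \otimes c_{\sigma}$. This involution interchanges the two vectors.
\end{proof}

\section{Nonvanishing of the restriction}\label{sec-nonvan}

We use the following quaternionic form of Shimizu's theorem, proved in \cite{IP1} by means of the Rallis inner product formula. Note that $\pi^D$ exists, since $\pi_{\tau}$ and $\pi_q$ are square-integrable.

\begin{thm}[Shimizu, Ichino--Prasanna]\label{Shimizu}
The theta lift of $\pi^D$ to the connected similitude group of $V_1$ is $\pi^B \boxtimes \pi^{B_{\sigma}}$.
\end{thm}

\begin{prop}\label{nonzero}
There are a good representation $\gamma$ and a level $U$ such that $r_{\pi}(H(S)_{\lambda}) \neq 0$.
\end{prop}

\begin{proof}
Choose $f \in \pi^B \boxtimes \pi^{B_{\sigma}}$ corresponding to a harmonic $3$-form $\omega_f$ that is holomorphic on $X_B$ and antiholomorphic on $X_{B_{\sigma}}$. After translating at the finite places we may assume that $f(1) \neq 0$. Define a function on $[D^1]$ by
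$$
\ell(\varphi_1)(g):=\int_{G_1(F) \backslash G_1(\A)}\Theta_1(g,h;\varphi_1)\overline{f(h)}\,dh.
$$
By Theorem \ref{Shimizu} the restriction of $f$ to $G_1(\A)$ is a sum of theta lifts from $D^1$, so $\ell$ is not identically zero. The map $\ell$ is equivariant for $D^1$, and it factors through the projection onto the $K_1$-type of $f$.

We claim that at each real place this isotypic part of the Fock model of $V_1$ is generated by one vector under the Lie algebra of $D^1$. At $\tau$ the type is $\delta$, which occurs only in the vacuum. At a real place other than $\sigma,\tau$ the type is trivial. The invariants are the polynomials in the quadratic form, and they are generated by the vacuum. At $\sigma$ choose isotropic coordinates $z,z'$ on the positive plane and $w,w'$ on the negative plane. The weights $(2,-2)$ of $f$ correspond to the character of $z^2$, for a suitable labeling of $z,z'$. The isotypic part is then $z^2\CC[zz',ww']$. The Lie algebra contains two operators whose terms of highest degree are multiplication by $zz'$ and by $ww'$. By induction on the degree, $z^2$ is a generator.

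Thus $a:=\ell(\varphi_1)$ is nonzero for some $\varphi_1$ that is $z^2$ at $\sigma$ and the vacuum at the other real places. Choose $\varphi_2$, equal to the vacuum at all real places, such that $b:=\Theta_2(\cdot,1;\varphi_2)$ is nonzero. At $\sigma$ the functions $a$ and $b$ have weights $\pm 2$ and $\pm 1$ respectively.

Next we show that $\varphi_1$ can be changed at one finite place so that $ab$ has a good constituent. Let $v$ be a finite place, inert in $E$, at which all the data are unramified. Let $v' \neq v,q$ be another finite place. Write $a_x(g)=a(gx)$. For $x \in D^1(F_{v'})$ we have $a_x=\ell(x\varphi_1)$. Suppose that none of the functions $a_xb$ has a good constituent. Their constituents are nontrivial, since the weight at $\sigma$ is odd. They are spherical at $v$, with adjoint Satake parameter $(-1,1,-1)$, since $\eta_v$ takes the value $-1$ on a uniformizer $\varpi$. The same is true of the constituents of the binary theta series $b$. The spherical function with this parameter takes the value $\theta=-|\varpi|_v \neq 0$ at $y=\mathrm{diag}(\varpi,\varpi^{-1})$. Therefore, for the inner product of $L^2([D^1])$ with total mass one,
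$$
\big((a_xb)_y,\,a_xb\big)=\theta\,\|a_xb\|^2, \qquad (b_y,b)=\theta\,\|b\|^2.
$$
Let $x$ tend to infinity. By strong approximation and the Howe--Moore theorem the action of $D^1(F_{v'})$ on $[D^1]$ is mixing, so the first identity becomes
$$
(a_y,a)(b_y,b)=\theta\,\|a\|^2\|b\|^2.
$$
Hence $(a_y,a)=\|a\|^2$, that is, $a_y=a$. Since $y$ and the maximal compact subgroup generate $D^1(F_v)$, strong approximation shows that $a$ is constant. This contradicts its weight at $\sigma$. We may therefore assume that
\begin{equation}\label{ab}
(ab,\phi) \neq 0
\end{equation}
for some automorphic form $\phi$ in a good representation $\gamma$.

Let $\varphi_{\mathrm{KM}} \in \Hom_{K_{\sigma}}(\wedge^2\pp_{\sigma},\cF_{\sigma})$ be the projection onto $\Sym^2\CC^4 \otimes \wedge^2\CC^2$, followed by the inclusion of the quadratic polynomials on $\CC^4$. Up to a scalar this is the form of Kudla and Millson, and it is closed \cite{KM}. Let $\varphi$ be equal to $\varphi_{\mathrm{KM}}$ at $\sigma$ and to $\varphi_1 \otimes \varphi_2$ at all other places, and put
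$$
\beta(h):=\int_{[D^1]}\Theta(g,h;\varphi)\overline{\phi(g)}\,dg.
$$
For small $U$ this is an element of $C^2(\cA_{\lambda})$. It is a cocycle, because $\varphi_{\mathrm{KM}}$ is closed and $\pp_{\tau}^-$ kills the vacuum.

Let $Y \in \wedge^2\pp_{\sigma}$ be the product of the holomorphic tangent vector of $X_B$ at $\sigma$ and the antiholomorphic tangent vector of $X_{B_{\sigma}}$. Then $\varphi_{\mathrm{KM}}(Y)$ is a nonzero multiple of $z^2$ times the vacuum of $V_{2,\sigma}$. By \eqref{seesaw}, up to nonzero constants,
$$
\int_Z \iota^*\beta \wedge \jmath^*\overline{\omega}_f=\int_{G_1(F) \backslash G_1(\A)}\beta(Y)(h)\overline{f(h)}\,dh=(ab,\phi).
$$
The change in the order of integration is allowed because $f$ is cuspidal and $[D^1]$ is compact. By \eqref{ab} we have $r_{\pi}(\beta) \neq 0$.
\end{proof}

\begin{cor}\label{xi-rational}
A nonzero multiple of $\xi$ lies in $M_{\dR} \otimes M_{\sigma,\dR}$.
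\end{cor}

\begin{proof}
By Proposition \ref{rational} the space $H(S)_{\lambda}$ is defined over $\Qb$, and so is a multiple of $r_{\pi}$, for the de Rham structure on the target. Its image is thus a rational subspace. It is nonzero by Proposition \ref{nonzero} and is contained in $\xi \otimes \pi^{B,\infty} \otimes \pi^{B_{\sigma},\infty}$ by Corollary \ref{line}.
\end{proof}

\section{Proofs of the main theorems}\label{sec-main}

We begin with the period relation. Recall that $\Phi$ was defined in \eqref{Phi} and respects the Hodge decompositions.

\begin{proof}[Proof of Theorem \ref{thm-periods}]
For $v \in \{\sigma,\tau\}$ complete $\omega_v$ to a basis $\omega_v,\omega_v'$ of $M_{v,\dR}$. The alternating tensor $\omega_{\sigma} \otimes c_{\sigma}\omega_{\sigma}-c_{\sigma}\omega_{\sigma} \otimes \omega_{\sigma}$ is a multiple of $\omega_{\sigma} \otimes \omega_{\sigma}'-\omega_{\sigma}' \otimes \omega_{\sigma}$. Apply $x \mapsto \Phi(x \otimes \omega_{\tau})$ to the first factor. By \eqref{xi} we find that $\xi$ is a nonzero multiple of
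$$
\omega \otimes \omega_{\sigma}'-\Phi(\omega_{\sigma}' \otimes \omega_{\tau}) \otimes \omega_{\sigma}.
$$
Since $\omega \in M_{\dR}$, Corollary \ref{xi-rational} implies that
$$
x_{\sigma}:=\Phi(\omega_{\sigma}' \otimes \omega_{\tau}) \in M_{\dR}.
$$
Interchanging $\sigma$ and $\tau$ in \S\S \ref{sec-aux}--\ref{sec-nonvan}, we get $x_{\tau}:=\Phi(\omega_{\sigma} \otimes \omega_{\tau}') \in M_{\dR}$.

Give $M_{\sigma} \otimes M_{\tau}$ the product pairing. By \eqref{pairing} there is a $\mu \in \CC^{\times}$ such that
\begin{equation}\label{mu}
\langle \Phi x,\Phi y\rangle=\mu\langle x,y\rangle.
\end{equation}
Evaluating $\langle x_{\sigma},x_{\tau}\rangle$ shows that $\mu \in \Qb^{\times}$. The orthogonal complement of $x_{\sigma}$ and $x_{\tau}$ is a nondegenerate plane that is rational for the de Rham structure. So are its two isotropic lines, which are spanned by $\omega$ and by $\Phi(\omega_{\sigma}' \otimes \omega_{\tau}')$. These two vectors pair to an element of $(2\pi i)^2\Qb^{\times}$ by \eqref{mu}. Hence $\Phi(\omega_{\sigma}' \otimes \omega_{\tau}') \in M_{\dR}$, and $\Phi$ respects the de Rham structures.

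We turn to the Betti structures. From \eqref{t} and \eqref{mu} we obtain
$$
t(\varepsilon,\varepsilon')\,t(-\varepsilon,-\varepsilon') \sim \mu \sim 1.
$$
Put $t_1=t(+,+)$ and $t_2=t(+,-)$. Corollary \ref{Betti} now says that $(t_1t_2)^2 \sim 1$ and $(t_1/t_2)^2 \sim 1$. So all four numbers $t(\varepsilon,\varepsilon')$ are algebraic, and $\Phi$ respects the Betti structures by \eqref{t}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $x \in H^{2}(X(\CC),2\pi i\QQ) \cap H^{2}_{\dR}(X/\Qb)$. It suffices to prove that $x$ is orthogonal to $H^0(X,\Omega^2)$. Indeed, $x$ then has type $(1,1)$, so it lies in the span of the divisor classes by the Lefschetz theorem, and the N\'eron--Severi groups of $X$ over $\Qb$ and over $\CC$ agree.

Let $U' \leq U$ be neat, and let $X'$ be a smooth compactification of $X_B^{U'}$. The pullback $x'$ of $x$ under the dominant rational map from $X'$ to $X$ is again a de Rham--Betti class. A holomorphic $2$-form on $X$ pulls back to a cusp form of weight two and level $U$. So we need only show that the $\pi^{B,\infty}$-isotypic component of $x'|_{X_B^{U'}}$ has type $(1,1)$ whenever $(\pi^{B,\infty})^U \neq 0$.

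The coordinates of this component in a $\Qb$-basis of $\pi^{B,\infty}$ are de Rham--Betti classes in $M_B(\pi)(1)$. By hypothesis Theorem \ref{thm-periods} applies to $\pi$. It identifies $M_B(\pi)(1)$, with its Hodge decomposition, with a summand of $H^2(J_{\sigma} \times J_{\tau})(1)$. Here $J_v$ is the Jacobian of a Shimura curve attached to $B_v$. By Theorem \ref{Wus} our classes correspond to linear combinations of divisor classes, and so they have type $(1,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-products}]
By Theorem \ref{thm-periods} the tensor product in question is a product of $2r$ structures of the form $P=M_A(\pi)$, where $X_A$ is a curve and $\pi$ is nondihedral. Each is a summand of $H^1(J)$, for a Jacobian $J$, with $h^{1,0}=h^{0,1}=1$ and determinant $\Qb(-1)$. By Proposition \ref{count} it is enough to check that $P$ is simple.

If it is not, then by Theorem \ref{Wus} it is split by an idempotent of $\mathrm{End}(J) \otimes \Qb$, and this idempotent is defined over a number field. The $\ell$-adic realization of $P$ is the Galois representation attached to $\pi$, up to twist \cite{Ca}. It would then be reducible on an open subgroup for every $\ell$. But for large $\ell$ its reduction has image containing $\SL_2(\mathbb{F}_{\ell})$ \cite[Proposition 3.8]{Di}, so the Zariski closure of its image contains $\SL_2$. This is a contradiction.
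\end{proof}

\end{document}
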